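\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{rmkintro}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ff}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Oo}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\hh}{\mathcal H}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\p}{\mathfrak p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bd}{\mathbf d}
\newcommand{\bG}{\boldsymbol\Gamma}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\RG}{\mathrm R\Gamma}
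\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Higher Hida theory for Hilbert modular varieties at an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $p$ any prime, possibly $2$ or ramified in $F$. For each set $J$ of embeddings of $F$ we construct perfect complexes over an Iwasawa algebra which interpolate the ordinary coherent cohomology of the Hilbert modular variety in the weights that are non-positive exactly at $J$, and we bound their amplitude. This removes all hypotheses on $p$ from a theorem of Grossi. No localisation at a maximal ideal of the Hecke algebra is made. When $J$ separates two embeddings above the same prime, the complexes reduce to a single projective module.
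\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the work of Hida \cite{Hid89,Hid02}, ordinary Hilbert modular forms vary in families over an Iwasawa algebra. Pilloni \cite{Pil} found that classes of positive degree in the coherent cohomology of a Shimura variety can vary in the same way. This higher Hida theory has since been developed for $\mathrm{GSp}_4$ at totally split primes \cite{BCGP}, for modular curves \cite{BP1} and for Siegel varieties \cite{BP3}. Higher Coleman theory \cite{BP2} allows groups which are only quasi-split at $p$, but it inverts $p$.

For Hilbert modular varieties, Grossi \cite{Gro} constructed the integral theory in all degrees when $p\geq5$ splits completely; see \cite{GLZ} for a variant with level at $p$. Her construction takes place on the ordinary locus, with one support condition for each prime above $p$. It therefore cannot reach a weight which has different signs at two embeddings above the same prime. In such a weight the operator $T_p$ modulo $p$ is in fact supported on the \emph{non-ordinary} locus. The first example is $H^1$ of a Hilbert modular surface at an inert prime. In this paper we treat all primes and all choices of signs.

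\subsection{Main results}
Let $F$ be totally real of degree $n$ and let $p$ be any prime. Let $R$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with maximal ideal $\wp$ and residue field $\Ff$. Let $\Sigma=\coprod_{\p\mid p}\Sigma_\p$ be the set of embeddings $\Oo_F\to R$. Let $X/R$ be a smooth toroidal compactification, with boundary $D$, of the Pappas--Rapoport model of the Hilbert modular variety of sufficiently small level $K$ prime to $p$. For unramified $p$ this is the usual smooth model. Put
\[
\TT=(\Oo_F\otimes\Z_p)^\times\times(\Oo_F\otimes\Z_p)^\times,\qquad \Lambda=R[[\TT/\overline{\mathcal U}]],
\]
where $\mathcal U=K\cap\Oo_F^\times$ is embedded by $\mu\mapsto(\mu,\mu^2)$. A weight $\kappa=(\underline k,w)\in\Z^\Sigma\times\Z$, with $k_\tau\equiv w \bmod 2$, defines an automorphic line bundle $\underline\omega^\kappa$. It also defines a homomorphism $\kappa:\Lambda\to R$ by
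\begin{equation}\label{eq:weight}
(t,t')\mapsto\prod_\tau\tau(t)^{x_\tau}\tau(t')^{y_\tau},\qquad x_\tau=|k_\tau-1|,\quad y_\tau=\frac{w-1-x_\tau}2 .
\end{equation}

Let $J\subset\Sigma$. We call $J$ \emph{pure} if it is a union of sets $\Sigma_\p$, and \emph{mixed} otherwise. We call $\kappa$ \emph{$J$-admissible} if
\[
k_\tau\leq0\ \text{ for }\tau\in J,\qquad k_\tau\geq2\ \text{ for }\tau\notin J,\qquad\text{each $\Sigma_\p$ contains some $\tau$ with }k_\tau\notin\{0,2\}.
\]

\begin{thmintro}[Theorem \ref{mainthm}]
For every prime $p$ and every $J\subset\Sigma$ there are perfect complexes of $\Lambda$-modules $M_J^\bullet$ and $N_J^\bullet$, with an action of the Hecke operators away from $p$ and the level, such that:
\begin{itemize}
\item[(i)] For every $J$-admissible weight $\kappa$ there are Hecke equivariant isomorphisms
\[
M_J^\bullet\otimes^L_{\Lambda,\kappa}R\simeq e(T_p)\RG(X,\underline\omega^\kappa),\qquad
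N_J^\bullet\otimes^L_{\Lambda,\kappa}R\simeq e(T_p)\RG(X,\underline\omega^\kappa(-D)).
\]
\item[(ii)] $M_J^\bullet$ has projective amplitude in $[\#J,n]$, and $N_J^\bullet$ has projective amplitude in $[0,\#J]$.
\item[(iii)] If $J$ is mixed, then $M_J^\bullet=N_J^\bullet$ is a finite projective $\Lambda$-module placed in degree $\#J$.
\end{itemize}
\end{thmintro}

If $p$ splits completely, every $J$ is pure and admissibility says that $k_\tau\leq-1$ on $J$ and $k_\tau\geq3$ off $J$. This is the range of \cite{Gro}. Part (iii) has no counterpart there, where concentration in one degree is obtained after localising at a non-Eisenstein maximal ideal. It shows that in an admissible weight with $J$ mixed, the whole ordinary cohomology is torsion free and lies in degree $\#J$, including its residually Eisenstein part.

\begin{rmkintro}
The last admissibility condition cannot be dropped: for $F=\Q$, the weight $2$ specialisation of Hida's module contains the forms which are new at $p$. For mixed $J$, the weights it excludes are described at Iwahori level in Remark \ref{rmk:iwahori}. Weights with some $k_\tau=1$ belong to no $J$ and are not treated. The isomorphisms in (i) come from a compactness argument, and we do not claim that they are canonical.
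\end{rmkintro}

\subsection{Strategy}
The special fibre at Iwahori level has a smooth closed stratum $C_J$ attached to $J$. Raising all the $|k_\tau-1|$ by $N$ multiplies the correspondence $T_p$ by $s^N$, where $s$ is a section which modulo $\wp$ is invertible only on an open part of $C_J$. For large $N$ this clears all poles, so modulo $\wp^m$ the ordinary cohomology only depends on chains of isogenies along which $s$ is invertible. Infinite chains of this kind carry an Igusa tower, which gives the interpolation. Extending a sheaf arbitrarily and then taking ordinary parts is a method of \cite{BCGP,Gro,BP3}, and our tower is modelled on the perfect Igusa varieties of \cite{CS}.

The main difficulty is to pass from a given weight to very large weights modulo $\wp^m$. For pure $J$ one multiplies by a Hasse invariant. For mixed $J$ we use instead a section $\gamma$ on chains of two isogenies, built from Raynaud's theory. It is an integral form of the fact that $U_p$ is monotone for the degree function of \cite{Far}. The identities that it satisfies follow from Diamond's description \cite{Dia1} of the fibres of the degeneracy maps, by the dicing method of \cite{DKS}.

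For the amplitude, we bound the cohomological dimension by means of an affine stratification, as in \cite{RV}. The strata are cut out by generalised Hasse invariants in the spirit of \cite{Box,GK}, which we read off from a periodic path in the Bruhat--Tits tree. The cancellation of signs in that argument resembles the combinatorics of \cite{TX}.

\subsection{Outline of the paper}
In \S\ref{sec:prelim} we list the geometric facts that we use. In \S\ref{sec:hecke} we define $T_p$ with general coefficients and show how to raise the weight. In \S\ref{sec:modp} we prove the vanishing theorem modulo $\wp$, and in \S\ref{sec:char0} we construct the families.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hilbert modular varieties and automorphic vector bundles}
References for this subsection are \cite{PR,RX,Dia1,Dia3}. We take $K=K^p\mathrm{GL}_2(\Oo_F\otimes\Z_p)$ with $K^p$ sufficiently small. In particular the elements of $\mathcal U$ have norm $1$ and, as in \cite{Gro}, $\det K\cap\Oo_{F,+}^\times=\mathcal U^2$. Fix a totally positive $\varpi\in\Oo_F$ which is a uniformiser at every $\p\mid p$. Put $R_m=R/\wp^m$. Abelian schemes are taken up to prime-to-$p$ isogeny.

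Let $\p\mid p$ have ramification index $e_\p$ and residue field $\Ff_q$, with $q=p^{f_\p}$. For each $\theta:\Ff_q\to\Ff$, number the elements of $\Sigma_\p$ above $\theta$ as $(\theta,1),\dots,(\theta,e_\p)$. For $\tau=(\theta,j)$ put
\[
\sigma\tau=(\theta,j+1),\ \ \nu_\tau=1\quad\text{if }j<e_\p;\qquad\quad \sigma\tau=(\theta^p,1),\ \ \nu_\tau=p\quad\text{if }j=e_\p .
\]
Consider the moduli space of polarised Hilbert--Blumenthal abelian schemes $A$ with level structure and with $\Oo_F$-stable filtrations $0=\Fil^0_\theta\subset\dots\subset\Fil^{e_\p}_\theta=\omega_{A,\theta}$, such that $\omega_\tau=\Fil_\theta^j/\Fil_\theta^{j-1}$ is a line bundle on which $\Oo_F$ acts through $\tau=(\theta,j)$. Its quotient by rescaling of the polarisation is the Pappas--Rapoport model $Y$, which is smooth over $R$ of relative dimension $n$.

As a subquotient of $H^1_{\rm dR}(A)_\theta$ we have the rank two bundle $\hh_\tau=(\varpi-\tau(\varpi))^{-1}\Fil_\theta^{j-1}/\Fil_\theta^{j-1}$, with an exact sequence
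\begin{equation}\label{eq:hodge}
0\to\omega_\tau\to\hh_\tau\to\omega'_\tau\to0 .
\end{equation}
Put $\delta_\tau=\wedge^2\hh_\tau$, $\omega=\bigotimes\omega_\tau$ and $\underline\omega^\kappa=\bigotimes\omega_\tau^{k_\tau}\delta_\tau^{(w-k_\tau)/2}$. The polarisation trivialises $\delta_\tau$ on the moduli space. Modulo $\wp$ there is a second exact sequence, functorial in $A$:
\begin{equation}\label{eq:conj}
0\to(\omega'_\tau)^{\nu_\tau}\to\hh_{\sigma\tau}\to\omega_\tau^{\nu_\tau}\to0 .
\end{equation}
Its maps come from the inclusion and from $\varpi$ if $\nu_\tau=1$, and from Frobenius and Verschiebung if $\nu_\tau=p$. The composites $h_\tau:\omega_{\sigma\tau}\to\omega_\tau^{\nu_\tau}$ are the partial Hasse invariants. By \cite{RX} their zero loci are smooth and proper, and meet transversally. Their union is the non-ordinary locus. Also by \cite[\S2]{RX}, the line bundle
\begin{equation}\label{eq:ample}
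\mathcal A=\bigotimes\omega_{(\theta,j)}^{M+j}
\end{equation}
is ample on each component of the special fibre of the moduli space for $M\gg0$.

All these objects live on the quotient stack, a gerbe over $Y$. They descend to $Y$ when $\mathcal U$, acting by automorphisms of $A$, acts trivially on them. We omit the gerbe from the notation, and only take cohomology of objects that descend.

\subsection{Iwahori level}\label{sec:iw}
Let $Y_0(p)$ be the model of Iwahori level at all $\p\mid p$. It classifies isogenies $\psi:A_0\to A_1$ respecting the filtrations and the other structures, whose kernel is the product over $\p\mid p$ of subgroups of $A_0[\p]$ of order $\#(\Oo_F/\p)$. The proper maps $p_1,p_2:Y_0(p)\to Y$ record $A_0$ and $A_1$. Put $\psi'=\varpi\psi^{-1}$. We write $Y_0(\p)$ for the analogous model with level at one prime; what follows holds for it with $\Sigma_\p$ in place of $\Sigma$.

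Let $f_\tau$ and $f'_\tau$ be the maps induced by $\psi$ and $\psi'$ on $\hh_\tau$. They have rank one at each point of the special fibre, and $\tau(\varpi)^{-1}\wedge^2f_\tau$ identifies $p_2^*\delta_\tau$ with $p_1^*\delta_\tau$. Put $\N_\tau=p_1^*\omega_\tau\otimes p_2^*\omega_\tau^{-1}$. On $\omega_\tau$ and $\omega'_\tau$ the map $f_\tau$ is given by sections $a_\tau$ of $\N_\tau$ and $b_\tau$ of $\N_\tau^{-1}$, with $a_\tau b_\tau=\tau(\varpi)$. For $f'_\tau$ their roles are exchanged. For $I\subset\Sigma$, we write $\N_I,a_I,b_I$ for the products over $I$. Let $C_J$ be the closed subscheme of the special fibre where
\[
a_\tau=0\ \text{ for }\tau\in J,\qquad b_\tau=0\ \text{ for }\tau\notin J .
\]
We use three known results.
\begin{itemize}
\item[(G1)] (\cite[\S3]{ERX}, \cite{Dia1}.) Near a point of the special fibre, the pairs $(a_\tau,b_\tau)$ of which both members vanish at the point define a smooth map to the product of the schemes $\Spec R[a_\tau,b_\tau]/(a_\tau b_\tau-\tau(\varpi))$. In particular $Y_0(p)$ is flat and normal, and $C_J$ is smooth of dimension $n$.
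\item[(G2)] (\cite[Theorem A]{Dia1}.) We have $p_1^!\Oo\simeq\N_\Sigma^{-1}$. On the generic fibre the usual trace corresponds to $b_\Sigma$.
\item[(G3)] (\cite[Theorem B]{Dia1}.) Let $J\subset\Sigma_\p$ and $\rho=\#\{\tau\in J:\sigma\tau\notin J\}$. On $C_J\subset Y_0(\p)$, each non-empty geometric fibre of $p_1$ is the product of $(\mathbb P^1)^\rho$ and copies of $\Spec\overline\Ff[t]/t^p$.
\end{itemize}

\subsection{Compactifications}
We choose projective toroidal compactifications $X$ and $X_0(p)$, smooth along the boundary, to which $p_1$ and $p_2$ extend \cite{Lan,Dia2}. The bundles, maps and exact sequences above extend, and $C_J$ is defined in $X_0(p)$ by the same equations. The boundary is ordinary. The ordinary locus of the minimal compactification is affine, and cuspidal automorphic bundles have no higher direct images to it \cite[\S4.4]{Lan}. So for any product $\mathcal L$ of powers of the $\omega_\tau$ and $\delta_\tau$,
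\begin{equation}\label{eq:lan}
H^j(X_\Ff^{\rm ord},\mathcal L(-D))=0\qquad\text{for }j>0 .
\end{equation}

\subsection{Dieudonn\'e modules and trees}\label{sec:trees}
Let $A$ be a point of the moduli space over a perfect $\Ff$-algebra $S$. Its contravariant Dieudonn\'e module $\DD$, with Frobenius $\mathsf F$, is projective of rank two over $\Oo_F\otimes W(S)$. Fix $\p$ and $\theta$. Write an integer $a$ as $ie_\p+j$ with $1\le j\le e_\p$, and put $\tau_a=(\theta^{p^i},j)$. Let $L_a\subset\DD_\theta[1/p]$ be the image under $\mathsf F^{-i}$ of the preimage of $\Fil^j_{\theta^{p^i}}$ in $\DD_{\theta^{p^i}}$. These lattices form an increasing chain, and
\[
L_a/L_{a-1}=\omega_{\tau_a}^{1/p^i},\qquad L_{a+n_\p}=\Phi L_a,\qquad\text{where } n_\p=\#\Sigma_\p,\quad\Phi=\mathsf F^{-f_\p}.
\]
At a geometric point $z$, the homothety classes $v_a$ of the $L_a$ form a path in the Bruhat--Tits tree. We have $h_{\tau_a}(z)=0$ if and only if $v_{a+1}=v_{a-1}$. Let $\mathcal T_{\p,z}$ be the subtree traced by the path.

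Let $c_\p(z)$ be the number of infinite $\Phi$-orbits of edges of $\mathcal T_{\p,z}$, and put $c(z)=\sum_\p c_\p(z)$. Let $d_\p(z)$ be the translation length of $\Phi$, taken to be $0$ if $\Phi^2$ fixes a vertex. Then $d_\p(z)\le c_\p(z)\le n_\p$, and $c(z)<n$ if $z$ is not ordinary. The number $d_\p(z)$ is a fixed multiple of the difference of the two Newton slopes at $\p$. So $d_\p(z)\geq d$ is an open condition, invariant under isogeny.

For a point of $Y_0(p)$, the lattice $L_a(A_1)$ has colength one in $L_a(A_0)$. Hence
\begin{equation}\label{eq:tree}
a_{\tau_a}=0\iff v_a(A_1)=v_{a-1}(A_0),\qquad b_{\tau_a}=0\iff v_a(A_0)=v_{a-1}(A_1).
\end{equation}
In particular $h_\tau(A_0)=0$ on $C_J$ if $\tau\in J$ and $\sigma\tau\notin J$. For mixed $J$, the scheme $C_J$ is therefore proper and disjoint from the ordinary locus.

\section{Hecke operators and Hasse invariants}\label{sec:hecke}
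From now on $J$ is fixed and $C=C_J$. The letter $B$ denotes an $R$-algebra of finite cardinality. Pull-backs, push-forwards and tensor products are derived, and we often omit the tensor sign.

\subsection{Ordinary parts}
Call an endomorphism $T$ of $M\in D^b(B)$ \emph{finite} if some power of $T$ has finite image on $H^*(M)$. Then $T^i-T^j$ vanishes on cohomology for some $i<j$, so it is nilpotent and $B[T]$ is a finite ring. Thus $T^{k!}$ is eventually an idempotent $e(T)$. The summand $e(T)M$ has finite cohomology and $T$ is invertible on it. It is perfect if $M$ has finite Tor-dimension. If $T=\beta\alpha$ and $T'=\alpha\beta$, then $T$ is finite if and only if $T'$ is, and $\alpha$ and $\beta$ are isomorphisms on the ordinary parts.

Let $(Z_0,Z_1)$ be $(X,X_0(p))$ or $(Y,Y_0(p))$, over $R$ or over $B$, and let $\W$ be $\omega$ or $\omega(-D)$. By (G2) we have $p_2^*\omega=p_1^!\omega$ on $Y_0(p)$. This gives Diamond's trace
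\[
\tr:p_{1*}p_2^*\W\to\W .
\]
On the generic fibre it is $\mathrm N_{F/\Q}(\varpi)^{-1}$ times the usual trace composed with $\psi^*$. So it extends over the boundary of the generic fibre, and then over $X_0(p)$ by normality.

Let $Z_r=Z_1\times_{Z_0}\dots\times_{Z_0}Z_1$ be the \emph{derived} fibre product, which classifies chains $A_0\to\dots\to A_r$. We use derived schemes so that base change and the projection formula hold without flatness \cite{Lur}. Let $\pr_i:Z_r\to Z_0$ record $A_i$, and let $p_1,p_2:Z_{r+1}\to Z_r$ forget the last and the first isogeny. These maps are proper and of finite Tor-dimension. Base change of $\tr$ gives $\tr:p_{1*}\pr_{r+1}^*\W\to\pr_r^*\W$.

\begin{defi}
A \emph{system} of length $r$ is a perfect complex $\F$ on $Z_r$ with a structure map $u:p_2^*\F\to p_1^*\F$. Morphisms are maps commuting with $u$ in the derived category. A system defines an endomorphism $T=\tr\circ u\circ p_2^*$ of $\RG(Z_r,\F\otimes\pr_r^*\W)$. When we work over $B$ and $T$ is finite, $E(\F)$ denotes the ordinary part.
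\end{defi}

The complex $E(\F)$ is perfect and commutes with change of $B$. The pull-backs $p_1^*\F$ and $p_2^*\F$ are systems of length $r+1$. By base change their operators are $u\circ p_2^*\circ\tr$ and $p_2^*\circ\tr\circ u$. So we have isomorphisms
\begin{equation}\label{eq:length}
E(p_1^*\F)\xrightarrow{\ \tr\ }E(\F)\xrightarrow{\ p_2^*\ }E(p_2^*\F).
\end{equation}
We identify $\F$ with $p_1^*\F$, which lets us tensor systems of different lengths. We write $\sh i$ for the $i$-fold pull-back along $p_2$, of sheaves and of sections. Thus $u$ is a map $\F\sh1\to\F$.

Call a morphism $\phi:\F\to\G$ \emph{elementary} if there is a map $v:\G\sh1\to\F$ with $u_\F=v\circ\phi\sh1$ and $u_\G=\phi\circ v$. The two operators are then of the form $\beta\alpha$ and $\alpha\beta$, so $E(\phi)$ is an isomorphism. The identity and $u:\F\sh1\to\F$ are elementary, and so are tensor products of elementary morphisms. Hence \emph{shifting a tensor factor of a system does not change $E$}.

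\begin{rmk}\label{rmk:hecke}
Pull-back and trace along a change of tame level, or of cone decomposition, commute with $T$. In the interior this holds because the maps are finite \'etale and the squares are cartesian. On the compactification, the projection formula reduces it to identities between maps of direct images of $\W$. These are torsion free sheaves in degree $0$, by \cite[Theorem C]{Dia1} and vanishing for toric morphisms, so the identities follow from those in the interior. Hence the Hecke operators away from $p$ act on $E(\F)$ when $\F$ is invariant under prime-to-$p$ isogenies. All systems and maps constructed in this section are invariant in this sense.
\end{rmk}

\subsection{The operator $T_p$}
We have the following systems of length $0$:
\[
\mathbf a_\tau=(\omega_\tau,a_\tau),\qquad\mathbf b_\tau=(\omega'_\tau,b_\tau),\qquad\mathbf H_\tau=(\hh_\tau,f_\tau),\qquad\bd_\tau=(\delta_\tau,\tau(\varpi)^{-1}\wedge^2f_\tau).
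\]
Put $\bs_\tau=\mathbf a_\tau$ for $\tau\notin J$ and $\bs_\tau=\mathbf b_\tau$ for $\tau\in J$, and let $s_\tau$ be its structure map. Put $\bs=\bigotimes\bs_\tau$ and $s=\prod s_\tau$. For $x\in\Z_{\geq0}^\Sigma$ and $y\in\Z^\Sigma$ put $\bs^x\bd^y=\bigotimes\bs_\tau^{x_\tau}\bd_\tau^{y_\tau}$. We call this system \emph{admissible} if all $x_\tau\geq1$ and each $\Sigma_\p$ contains a $\tau$ with $x_\tau\geq2$.

If $\kappa$ is $J$-admissible and $x,y$ are as in \eqref{eq:weight}, then $\bs^x\bd^y$ is admissible and its tensor product with $\omega$ is $\underline\omega^\kappa$. We define $T_p$ to be the operator $T$ of this system. It is the naive Hecke correspondence divided by
\[
\prod_\tau\tau(\varpi)^{\min\{(w-k_\tau)/2+1,\,(w+k_\tau)/2\}}.
\]
Up to a unit, this is the normalisation of $\prod_\p T_\p$ in \cite{FP,Gro}.

The section $s$ kills the ideal of $C$ in the special fibre. So a map of vector bundles on $C$ extends by zero to the special fibre after multiplication by $s$. In particular, for a system $\F$ of vector bundles of length $0$ over $\Ff$, the operator $T$ of $\F\bs$ factors through the cohomology of $C$.

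\begin{lemma}\label{lem:open}
Let $J$ be mixed.
\begin{itemize}
\item[(i)] For any system $\F$ over $Y_B$, the operator $T$ of $\F\bs$ is finite.
\item[(ii)] For an admissible system over $R_m$, the complexes $E$ formed with $(X,\omega(-D))$, with $(X,\omega)$ and with $(Y,\omega)$ are naturally isomorphic.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Suppose $\wp^mB=0$, and let $h$ be a lift to $R_m$ of a power of the total Hasse invariant. On the ordinary locus $s$ is divisible by $\wp$, so $s\cdot s\sh1\cdots s\sh{m-1}$ vanishes there. This product is therefore killed by a power $h^k$, and $h^kT^m=0$. The kernel of $h^k$ on cohomology is finite, because the cone of $h^k$ is a bounded coherent complex with proper support.

(ii) It suffices to check this modulo $\wp$. As $C$ is proper and misses the boundary, the factorisation through $C$ gives a map from the cohomology of $Y$ to the cuspidal cohomology of $X$. Its composites with the natural maps are the three operators $T$.
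\end{proof}

Unless stated otherwise, we now take $Z_0=X$ if $J$ is pure and $Z_0=Y$ if $J$ is mixed. Then $E(\F\bs)$ is always defined. For systems over $R_m$, write $\G\sim\G'$ if they are joined by a chain of morphisms which induce isomorphisms on $E(\F\bs\otimes-)$ for all $\F$. Let $N_0$ be a multiple of $p^{m-1}$ and of the order of $R_m^\times$.

\subsection{Hasse invariants}
Let $\phi$ be a morphism between systems of vector bundles of length $0$ over $R_m$. Suppose it is \emph{elementary on $C$}, meaning that a map $v$ as above exists on $C$. Extending $sv$ by zero shows that $\phi\otimes\bs$ is elementary modulo $\wp$. By Nakayama's lemma, $\phi$ induces isomorphisms on $E(\F\bs\otimes-)$.

We write $\mathrm D^N$ for the divided power, so that $\mathrm D^N\mathcal V=(\Sym^N\mathcal V^\vee)^\vee$.

\begin{lemma}\label{lem:link}
Let $\mathbf V$ and $\mathbf l$ be systems of length $0$ over $R_m$, given by a vector bundle and a line bundle. Let $N_0\mid N$.
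\begin{itemize}
\item[(i)] Suppose that modulo $\wp$ the system $\mathbf l$ is a subbundle of $\mathbf V$, which on $C$ contains the image of $u_{\mathbf V}$. Then $\mathbf l^N\sim\Sym^N\mathbf V$.
\item[(ii)] Suppose that modulo $\wp$ the system $\mathbf l$ is a quotient of $\mathbf V$, through which $u_{\mathbf V}$ factors on $C$. Then $\mathbf l^N\sim\mathrm D^N\mathbf V$.
\end{itemize}
If the inclusion in (i) or the surjection in (ii) is a morphism of systems over $R_m$, both conclusions hold.
\end{lemma}
\begin{proof}
In (i) the inclusion $\phi$ is elementary on $C$. By functoriality so are $\Sym^N\phi$ and $\mathrm D^N\phi$. Since $p^{m-1}\mid N$, the $N$-th power in the symmetric algebra of a local lift of $\phi$ to $R_m$ does not depend on the lift. These powers therefore glue to a morphism of systems $\mathbf l^N\to\Sym^N\mathbf V$ lifting $\Sym^N\phi$. Part (ii) is dual. In the last assertion no lifting is needed.
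\end{proof}

\begin{lemma}\label{lem:spread}
If $N_0\mid N$, then $\bs_{\sigma\tau}^N\sim\bs_\tau^{\nu_\tau N}$.
\end{lemma}
\begin{proof}
Both \eqref{eq:hodge} and \eqref{eq:conj} are exact sequences of systems. In each, one end term is a power of $\bs_\tau$, and the structure map of the other vanishes on $C$. So Lemma \ref{lem:link} applies to both. By \eqref{eq:hodge}, $\bs_{\sigma\tau}^N$ is equivalent to both $\Sym^N\mathbf H_{\sigma\tau}$ and $\mathrm D^N\mathbf H_{\sigma\tau}$. By \eqref{eq:conj}, $\bs_\tau^{\nu_\tau N}$ is equivalent to one of them.
\end{proof}

\subsection{A substitute for the Hasse invariant}
In this subsection $J$ is mixed, so that $Z_0=Y$. Fix $\p$, and work over $R$ at first.

Let $\mathcal V_\theta$ be the summand of the augmentation ideal of $A[\p]$ on which $\Ff_q^\times$ acts by the Teichm\"uller lift of $\theta$. With $\psi^*$ it is a system $\mathbf V_\theta$ of length $0$. Let $G=\psi(A_0[\p])=(\ker\psi')[\p]$, and let $\mathcal R_\theta$ be the corresponding summand for $G$. As $Y_0(p)$ is flat over $R$, this is a line bundle. The structure map of $\mathbf V_\theta$ factors as
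\[
\mathcal V_\theta\sh1\twoheadrightarrow\mathcal R_\theta\hookrightarrow\mathcal V_\theta ,
\]
the second map being the inclusion of a subbundle. The composite $\mathcal R_\theta\sh1\to\mathcal V_\theta\sh1\to\mathcal R_\theta$ makes $\mathcal R_\theta$ a system $\mathbf r_\theta$ of length $1$. This composite is pull-back along $G\subset A_1[\p]\to G\sh1$. We put
\[
\bG=\bigotimes_\theta\mathbf r_\theta^{\,p-1},
\]
and let $\gamma$ be its structure map.

\begin{lemma}\label{lem:raynaud}
Over $R_m$, if $N_0\mid N$, then $\bG^N\sim\bigotimes_\theta\bs_{(\theta,e_\p)}^{(p-1)N}$.
\end{lemma}
\begin{proof}
By the factorisation above, the maps from $\mathbf r_\theta^N$ to $\Sym^N\mathbf V_\theta$ and to $\mathrm D^N\mathbf V_\theta$ are elementary. It remains to check that Lemma \ref{lem:link} applies to $\mathbf V_\theta$ and $\bs_\tau$, for $\tau=(\theta,e_\p)$. We work modulo $\wp$.

Let $\tau\notin J$. There is a functorial surjection $\mathcal V_\theta\to\omega_{A[\p],\theta}=\omega_{A,\theta}/\varpi\to\omega_\tau$. On $C$ we have $b_\tau=0$, so $\omega_\tau(A_1)$ is a quotient of $\omega_G$, the cokernel of $\psi'^*$ at $\p$. The surjection for $A_1$ therefore factors through $\mathcal R_\theta$, and identifies this line bundle with $\omega_\tau(A_1)$.

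Let $\tau\in J$. There is a functorial inclusion $\omega'_\tau\subset H^1(A,\Oo)[\p]=\mathrm{Hom}(A[\p],\mathbb G_a)$, valid after any base change. It makes $\omega'_\tau$ a subbundle of $\mathcal V_\theta$. On $C$ we have $a_\tau=0$, so the homomorphisms in $\omega'_\tau(A_0)$ vanish on $\psi'(A_1[\p])=(\ker\psi)[\p]$. They factor through $G$, and so $\omega'_\tau(A_0)=\mathcal R_\theta$.
\end{proof}

We next show that twisting by $\bG$ does not change the ordinary cohomology. By \cite[Th\'eor\`eme 1.4.1]{Ray}, the algebra $\Oo_G$ is generated by the $\mathcal R_\theta$, with relations given by the power maps $\mathcal R_\theta^p\to\mathcal R_{\theta^p}$. The product of these maps is a section of $\bigotimes\mathcal R_\theta^{1-p}$ which generates the Fitting ideal of $\omega_G$. So does $b_{\Sigma_\p}$. We identify $\bigotimes\mathcal R_\theta^{p-1}$ with $\N_{\Sigma_\p}$ in such a way that the two sections agree.

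The generic fibre of $Z_2$ is the disjoint union of the \emph{backtracking locus}, where $G\to G\sh1$ is zero, and the locus where it is an isomorphism. This homomorphism commutes with the power maps. Hence, on the generic fibre,
\begin{equation}\label{eq:gamma}
\gamma=0\ \text{ on the backtracking locus},\qquad\gamma=b_{\Sigma_\p}\sh1/b_{\Sigma_\p}=a_{\Sigma_\p}/a_{\Sigma_\p}\sh1\ \text{ elsewhere.}
\end{equation}
Although $Z_2$ need not be flat, the next lemma allows certain identities to be checked on the generic fibre.

\begin{lemma}\label{lem:bundle}
For $I\subset\Sigma_\p$, the direct images $p_{1*}\N_I^{-1}$ and $p_{2*}\N_I$ from $Y_0(\p)$ to $Y$ are vector bundles in degree $0$.
\end{lemma}
\begin{proof}
The two cases are exchanged by $\psi\mapsto\psi'$. Since $p_1$ is proper, and finite \'etale on the generic fibre, it suffices to treat $p_{1*}\N_I^{-1}$ modulo $\wp$. There we have exact sequences
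\[
0\to\N_\tau^{-1}|_{b_\tau=0}\xrightarrow{a_\tau}\Oo\to\Oo|_{a_\tau=0}\to0,\qquad
0\to\Oo|_{a_\tau=0}\xrightarrow{b_\tau}\N_\tau^{-1}\to\N_\tau^{-1}|_{b_\tau=0}\to0 .
\]
Tensor together the first for $\tau\in\Sigma_\p\setminus I$ and the second for $\tau\in I$. By (G1) this filters $\N_I^{-1}$, with graded pieces $\mathcal Q_{J'}=\N^{-1}_{\Sigma_\p\setminus J'}|_{C_{J'}}$ for $J'\subset\Sigma_\p$.

The scheme $C_{J'}$ meets the other components along the divisor of $a_{\Sigma_\p\setminus J'}b_{J'}$. By (G2) and adjunction, its dualising sheaf relative to $Y_\Ff$ is $\mathcal Q_{J'}^2$. By \eqref{eq:tree}, $p_1$ maps $C_{J'}$ to the smooth subscheme where $h_\tau=0$ for all $\tau\in J'$ with $\sigma\tau\notin J'$. This subscheme has codimension $\rho$, in the notation of (G3), and the fibres have dimension $\rho$. So the map to it is flat, and $\mathcal Q_{J'}^2$ restricts to the dualising sheaf of each fibre. Thus $\mathcal Q_{J'}$ restricts to $\Oo(-1,\dots,-1)$ on the reduced fibre $(\mathbb P^1)^\rho$.

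If $\rho>0$, filtering by ideals of the artinian factor shows that $\mathcal Q_{J'}$ has no cohomology on any fibre, so $p_{1*}\mathcal Q_{J'}=0$. If $\rho=0$, then $C_{J'}\to Y_\Ff$ is finite flat and $p_{1*}\mathcal Q_{J'}$ is a vector bundle.
\end{proof}

Put $I=\Sigma_\p\setminus J$ and $I'=\Sigma_\p\cap J$. On $Z_2$ define
\[
t=a_I\cdot b_{I'}\sh1,\qquad t'=a_I\sh1\cdot b_{I'},\qquad\partial=t-\gamma t' .
\]
Here $t$ and $\gamma t'$ are both sections of $\mathcal M=\N_I\otimes\N_{I'}^{-1}\sh1$.

\begin{lemma}\label{lem:identities}
We have $\gamma\partial=0$. For $\tau\in\Sigma_\p$ we have $s_\tau\cdot s_\tau\sh1\cdot\partial=0$ modulo $\wp$.
\end{lemma}
\begin{proof}
These sections only involve $A_1$ and the $\p$-parts of the two isogenies. So we may replace $Z_2$ by the derived fibre product $Y_0(\p)\times_YY_0(\p)$. By the K\"unneth formula,
\[
H^0(Z_2,\mathcal M)=H^0(Y,p_{2*}\N_I\otimes p_{1*}\N_{I'}^{-1}),
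\]
and this is $p$-torsion free by Lemma \ref{lem:bundle}.

Let $\Delta:Y_0(\p)\to Z_2$ be the section $\psi\mapsto(\psi,\psi')$ of $p_1$. Its generic fibre is the backtracking locus. The identity $p_{1*}\Delta_*\Oo=\Oo$ is adjoint to a map $\Delta_*\Oo\to p_1^!\Oo=\N_{\Sigma_\p}^{-1}\sh1$. Twist it by $\N_I\otimes\N_I\sh1$, whose pull-back by $\Delta$ is trivialised by $a_I/b_I\sh1$. We get a map $\Delta_*\Oo\to\mathcal M$. By (G2), on the generic fibre the image of $1$ is $t$ on the backtracking locus and $0$ elsewhere. By \eqref{eq:gamma} the same is true of $\partial$. So $\partial$ is the image of $1$.

It follows that $\partial$ is killed by every section whose pull-back by $\Delta$ vanishes, and likewise modulo $\wp$. Finally $\Delta^*\gamma=0$, and $\Delta^*(s_\tau\cdot s_\tau\sh1)=a_\tau b_\tau$ vanishes modulo $\wp$.
\end{proof}

\begin{prop}\label{prop:gamma}
Let $\F$ be a system over $R_m$, let $\tau\in\Sigma_\p$ and $N\geq1$. Then
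\[
E(\F\bs\,\bG)\simeq E(\F\bs\,\bG^N),\qquad E(\F\bs\,\bs_\tau)\simeq E(\F\bs\,\bs_\tau\bG).
\]
\end{prop}
\begin{proof}
Shifting some factors of $\bigotimes_{\tau'\in\Sigma_\p}\bs_{\tau'}$ gives systems $\mathbf t$ and $\mathbf t'$ with structure maps $t$ and $t'$. Either may be substituted for this product without changing $E$. The systems $\mathbf t$ and $\bG\mathbf t'$ have the same underlying sheaf, and their structure maps differ by $\partial$. As $\gamma\partial=0$, we have $\bG\mathbf t=\bG^2\mathbf t'$. The first isomorphism follows by induction on $N$.

For the second, we compare systems $\F'\bs_\tau\mathbf t$ and $\F'\bs_\tau\bG\mathbf t'$. They give two operators $T_1,T_2$ on the same complex. Both structure maps contain the unshifted factor $s_\tau$. By the projection formula, $T_i=s_\tau\circ V_i$ for some map $V_i$. The map $(T_1-T_2)\circ s_\tau$ is induced by a multiple of $s_\tau\cdot s_\tau\sh1\cdot\partial$, so it vanishes modulo $\wp$. Hence, modulo $\wp$,
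\[
T_2T_1=T_1^2,\quad T_1T_2=T_2^2,\qquad\text{and so}\qquad e(T_2)e(T_1)=e(T_1),\quad e(T_1)e(T_2)=e(T_2).
\]
By Nakayama's lemma, $e(T_2)$ maps the image of $e(T_1)$ isomorphically onto the image of $e(T_2)$.
\end{proof}

\subsection{Raising the weight}
Now $J$ is again arbitrary.

\begin{prop}\label{prop:raise}
Let $\F=\bs^x\bd^y$ be an admissible system over $R_m$, and let $N$ be a positive multiple of $N_0$. There are positive multiples $N_\tau$ of $N$ and a Hecke equivariant isomorphism
\[
E(\F)\simeq E\Big(\F\otimes\bigotimes_{\tau\in\Sigma}\bs_\tau^{N_\tau}\Big).
\]
\end{prop}
\begin{proof}
We treat one prime $\p$ at a time. It suffices to raise the exponents in $\Sigma_\p$ by non-negative multiples of $N$, one of which is at least $nN$. Indeed Lemma \ref{lem:spread} then spreads that one over all of $\Sigma_\p$. Choose $\tau\in\Sigma_\p$ with $x_\tau\geq2$.

If $J$ is mixed, Proposition \ref{prop:gamma} gives $E(\F)\simeq E(\F\bG^{nN})$, and we conclude by Lemma \ref{lem:raynaud}.

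Let $J$ be pure, and suppose first that $\Sigma_\p\cap J=\emptyset$. For $\tau'\in\Sigma_\p$, the two maps $\mathbf a_{\sigma\tau'}\to\mathbf H_{\sigma\tau'}\to\mathbf a_{\tau'}^{\nu_{\tau'}}$ modulo $\wp$ are elementary on $C$. Composing their tensor powers around the cycle $\Sigma_\p$ gives a morphism $\mathbf a_\tau\to\mathbf a_\tau^q$. It is multiplication by a section $h$ of $\omega_\tau^{q-1}$. Since $\F$ has $\bs\,\mathbf a_\tau$ as a tensor factor, all powers of $h$ are isomorphisms on ordinary parts modulo $\wp$. The section $h^{nN}$ has a canonical lift to $R_m$. Multiplication by this lift, followed by the ordinary projector, is a map $E(\F)\to E(\F\bs_\tau^{(q-1)nN})$. It is an isomorphism by Nakayama's lemma. If $\Sigma_\p\subset J$, argue in the same way with $\mathbf b_{\tau'}^{\nu_{\tau'}}\to\mathbf H_{\sigma\tau'}\to\mathbf b_{\sigma\tau'}$; the isomorphism then goes in the other direction.
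\end{proof}

\section{Higher Hida theory}

\subsection{Mod $p$ theory}\label{sec:modp}
Let $C_r$ be the derived space of chains of $r$ isogenies which all lie in $C$.

\begin{lemma}\label{lem:smooth}
Over $Y_\Ff$, the space $C_r$ is a smooth scheme of dimension $n$. The map $C_{r+2n}\to C_r$ which removes $n$ isogenies at each end has zero differential.
\end{lemma}
\begin{proof}
Consider first the underived fibre product. By Grothendieck--Messing theory, as in \cite[\S2]{RX}, lifting a chain along a square-zero thickening over $\Ff$ amounts to lifting all the $\Fil^j_\theta(A_i)$ compatibly with the isogenies. We do this by induction on $j$. Once the steps below $j$ are lifted, so are the bundles $\hh_\tau(A_i)$ for $\tau=(\theta,j)$ and the maps $f_\tau,f'_\tau$. These maps have rank one at each point and compose to zero. So $\im f_\tau=\ker f'_\tau$ and $\ker f_\tau=\im f'_\tau$ are line subbundles.

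If $\tau\notin J$, the equations of $C$ say that $\omega_\tau(A_i)=\im f_\tau$ for $i<r$, and $\omega_\tau(A_r)$ is arbitrary. If $\tau\in J$, they say that $\omega_\tau(A_i)=\ker f_\tau$ for $i>0$, and $\omega_\tau(A_0)$ is arbitrary. So the fibre product is smooth of dimension $n$. This is the expected dimension, so it equals the derived fibre product. The same induction shows that along a tangent vector, $\Fil^j_\theta(A_i)$ is constant for $j\le i\le r-j$. This proves the second assertion.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $Z\subset Y_{\overline\Ff}$ be a proper integral subscheme with generic point $\xi$. There is a dense affine open $Z^\circ\subset Z$ on which every $d_\p$ is constant, such that $c(z)<c(\xi)$ for $z\in Z\setminus Z^\circ$.
\end{lemma}
\begin{proof}
Lift $Z$ to the moduli space and replace it by its perfection. An equality $L_a=\varpi^kL_b$ at $\xi$ holds on all of $Z$. So we have $\Phi$-equivariant surjections $\mathcal T_{\p,\xi}\to\mathcal T_{\p,z}$. An oriented edge $\lambda=(v,v')$ of $\mathcal T_{\p,\xi}$ is represented by lattices $L\subset L'\subset\varpi^{-1}L$, and defines a line bundle $L'/L$. Write $[\lambda]$ for its class in $\mathrm{Pic}(Z)\otimes\Q$. Reversing $\lambda$ changes the sign of $[\lambda]$, and $[\Phi\lambda]=q^{-1}[\lambda]$. For consecutive edges $\lambda=(v,v')$ and $\lambda'=(v',v'')$, the map
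\[
L''/L'\to\varpi^{-1}L'/\varpi^{-1}L\simeq L'/L
\]
is a section of class $[\lambda]-[\lambda']$. It vanishes exactly where $v''=v$.

We orient each edge $\lambda$ with infinite orbit, and give it a successor $\lambda'$, as follows.
\begin{itemize}
\item If $d_\p(\xi)>0$, orient every edge towards the end $\lim_{k\to+\infty}\Phi^kv$, and let $\lambda'$ be the next edge towards that end.
\item If $d_\p(\xi)=0$, the $\Phi$-periodic vertices form a non-empty subtree. Orient the edges outside it towards it, and let $\lambda'$ be the next such edge when there is one. Otherwise $\lambda=(v,v')$ with $v'$ of period $k\geq1$, and we put $\lambda'=(v',\Phi^kv)$.
\end{itemize}
Let $h_\lambda$ be the section attached to $(\lambda,\lambda')$. It does not vanish at $\xi$, and its zero set only depends on the orbit of $\lambda$. Let $Z^\circ$ be the open set where no $h_\lambda$ vanishes, for any $\p$. If $d_\p(\xi)>0$, the axis of $\Phi$ remains a geodesic at the points of $Z^\circ$. So $d_\p$ is constant on $Z^\circ$ in all cases. If $h_\lambda(z)=0$, then $\lambda$ and $\lambda'$ have the same image in $\mathcal T_{\p,z}$. Either two infinite orbits merge or one becomes finite, so $c(z)<c(\xi)$.

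It remains to prove that $Z^\circ$ is affine. Let $\mathcal C$ be the cone spanned by the classes $[h_\lambda]$. We claim that $[\lambda]\in\mathcal C$ for each edge that we have oriented. Apply $[\lambda]=[h_\lambda]+[\lambda']$ repeatedly. In the first case we reach an edge $\mu$ of the axis, and later $\Phi\mu$, so that $(1-q^{-1})[\mu]\in\mathcal C$. In the second we reach an edge $\mu$ with $[h_\mu]=(1+q^{-k})[\mu]$. This proves the claim. An edge with finite orbit has class $0$.

Now consider the ample bundle \eqref{eq:ample}. The contribution of $\p$ to its class is
\[
\sum_{a\bmod n_\p}\alpha_a\,[(v_{a-1},v_a)],\qquad\alpha_{ie_\p+j}=p^i(M+j).
\]
For $M\gg0$ the positive numbers $\alpha_a$ increase with $a\in\Z$. Collect the terms belonging to the infinite orbit of an edge $\lambda$. We get $\sum\pm\alpha_a[\lambda]$, the sum being over the finitely many $a\in\Z$ at which the path crosses $\lambda$. The signs alternate, because the path lies in a tree. The last sign is $+$, because the path tends to the chosen end, or returns infinitely often to the periodic subtree. So the coefficient of $[\lambda]$ is positive, and $[\mathcal A]\in\mathcal C$.

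Hence a product of some of the $h_\lambda$ is a section of an ample bundle. Its non-vanishing locus is affine. Inside it, $Z^\circ$ is the non-vanishing locus of finitely many sections of line bundles, so $Z^\circ$ is affine.
\end{proof}

\begin{lemma}\label{lem:cd}
Let $V\subset Y_\Ff$ be the open set defined by $d_\p(z)\geq l_\p$ for all $\p$, for given integers $l_\p\geq0$. Let $Z\subset Y_\Ff$ be a proper subscheme on which $c\le c_0$. Then quasi-coherent sheaves on $Z\cap V$ have no cohomology in degrees $>c_0-\sum l_\p$.
\end{lemma}
\begin{proof}
We use induction on $c_0$. If $c_0<\sum l_\p$, then $Z\cap V$ is empty. Otherwise we may assume, after extending scalars, that $Z$ is integral and meets $V$. Then $Z^\circ\subset V$. Let $j:Z^\circ\to Z\cap V$ be the inclusion. For a quasi-coherent sheaf $\G$, the sheaf $j_*j^*\G$ has no higher cohomology. The kernel and cokernel of $\G\to j_*j^*\G$ are supported on $Z\setminus Z^\circ$, where $c\le c_0-1$. The long exact sequences complete the induction.
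\end{proof}

\begin{thm}\label{thm:vanishing}
Let $\bs^x\bd^y$ be an admissible system on $X_\Ff$. Then $E(\bs^x\bd^y)$ lies in degrees $[0,\#J]$ if $\W=\omega(-D)$, and in degrees $[\#J,n]$ if $\W=\omega$.
\end{thm}
\begin{proof}
Take $\W=\omega(-D)$. Put $\epsilon_\tau=-1$ for $\tau\in J$ and $\epsilon_\tau=1$ otherwise, and let $l_\p=\max(0,\sum_{\Sigma_\p}\epsilon_\tau)$. Let $V\subset X_\Ff$ be the union of the boundary and the open set of Lemma \ref{lem:cd}. Put $r=2n+2$. Since $T$ factors through $C$, we may use the formalism of \S\ref{sec:hecke} for the correspondence $(X_\Ff,C)$, with $\W\bs$ and $\tr\circ s$ in place of $\W$ and $\tr$. Our system then becomes $\F=\bs^{x-1}\bd^y$.

At an interior point of $C_r$, \eqref{eq:tree} gives
\begin{equation}\label{eq:shift}
v_a(A_i)=v_{a-1}(A_{i+\epsilon_{\tau_a}})
\end{equation}
whenever both abelian varieties belong to the chain.

\emph{Step 1: an ordinary class $\zeta$ is zero if $\pr_r^*\zeta$ vanishes on $\pr_r^{-1}(V)\subset C_r$.}
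On $C$, the image of $f_\tau$ is a system $\mathbf g_\tau$ of line bundles. It is a subsystem of $\mathbf H_\tau$ and a quotient of $\mathbf H_\tau\sh1$. By \eqref{eq:hodge} and \eqref{eq:conj},
\[
\mathbf g_\tau=\bs_\tau,\quad\mathbf g_{\sigma\tau}=\bs_\tau^{\nu_\tau}\sh1\quad(\tau\notin J);\qquad\quad
\mathbf g_\tau=\bs_\tau\sh1,\quad\mathbf g_{\sigma\tau}=\bs_\tau^{\nu_\tau}\quad(\tau\in J).
\]
So $\mathbf g_{\sigma\tau}\sh i\simeq\mathbf g_\tau^{\nu_\tau}\sh{i+\epsilon_\tau}$ for $i\geq1$. Let $\p$ have $l=l_\p>0$, and choose $\tau\in\Sigma_\p$ with $x_\tau\geq2$. Going once around $\Sigma_\p$ gives $\bs_\tau\sh{n+1}\simeq\bs_\tau^q\sh{n+1+l}$. Consider the iterated structure map
\[
\bs_\tau\sh{n+1+l}\to\bs_\tau\sh{n+1}\simeq\bs_\tau^q\sh{n+1+l}.
\]
It is multiplication by $H_\p=s_\tau\sh{n+1}\cdots s_\tau\sh{n+l}$, and it is a composite of elementary morphisms. So all powers of $H_\p$ induce isomorphisms on $E$, for any system with the tensor factor $\bs_\tau\sh{n+1+l}$.

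Let $H$ be the product of these $H_\p$. By shifting factors, we can map $\F\sh r$ by elementary morphisms to a system on $C_r$ having such a factor for each of these primes. By \eqref{eq:length}, if $\zeta\neq0$ then no power of $H$ kills $\pr_r^*\zeta$. So $\pr_r^*\zeta$ is non-zero on the locus $H\neq0$.

It remains to see that this locus lies over $V$. With $\p,\tau$ as above, choose $a$ with $\tau_a=\tau$ and put $w_i=v_{a-1}(A_i)$. The $w_i$ form a path, and \eqref{eq:shift} gives $\Phi w_i=w_{i+l}$ for $n\le i\le n+2$. By \eqref{eq:tree}, $s_\tau\sh i$ vanishes exactly when this path backtracks at $w_{i+1}$ (if $\tau\notin J$) or at $w_i$ (if $\tau\in J$). So where $H_\p\neq0$, the path does not backtrack at $l$ consecutive vertices. The $\Phi$-translates of this segment form a geodesic, and $d_\p=l$.

\emph{Step 2: $c\le\#J+\sum l_\p$ on the image of $\pr_r$.}
Fix $\p$, and let $j_\p=\#(J\cap\Sigma_\p)$. Cancel adjacent pairs $(+1,-1)$ in the periodic sequence $(\epsilon_{\tau_a})_a$ for as long as possible. This produces $\min(j_\p,n_\p-j_\p)$ disjoint pairs $a<b$ in each period. For each pair we have $b-a<n_\p$ and $\epsilon_{\tau_a}+\dots+\epsilon_{\tau_b}=0$, while $\epsilon_{\tau_{a'}}+\dots+\epsilon_{\tau_b}<0$ for $a<a'\le b$. Repeated use of \eqref{eq:shift} gives $v_b(A_r)=v_{a-1}(A_r)$ and $v_{b-1}(A_r)=v_a(A_r)$. So the $a$-th and $b$-th edges of the path of $A_r$ coincide, and
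\[
c_\p(A_r)\le n_\p-\min(j_\p,n_\p-j_\p)=j_\p+l_\p .
\]

\emph{Step 3: the upper bound.}
Let $\zeta$ be an ordinary class of degree $>\#J$. If $J$ is mixed, $C_r$ is smooth and proper, so $\pr_r$ factors through its reduced image $Z\subset Y_\Ff$. By Step 2 and Lemma \ref{lem:cd}, $\zeta$ vanishes on $Z\cap V$. If $J$ is pure, then $\sum l_\p=n-\#J$. By Lemma \ref{lem:cd}, sheaves supported on the non-ordinary part of $V$ have no cohomology in degrees $\geq\#J$. Together with \eqref{eq:lan}, this shows that $\zeta$ vanishes on $V$. In both cases $\zeta=0$ by Step 1.

\emph{Step 4: the lower bound.}
The canonical bundle of $X$ is $\omega^2(-D)\otimes\bigotimes\delta_\tau^{-1}$. So the Serre dual of the operator for $\W=\omega$ is the operator, for $\W=\omega(-D)$, of the transposed correspondence. That correspondence has universal isogeny $\psi'$, which exchanges $a_\tau$ and $b_\tau$. The dual system is $\bs^x\bd^{-x-y-1}$, formed for the set $\Sigma\setminus J$. In the interior, the transposed correspondence differs from $Y_0(p)$ only by a change of tame level structure, which plays no part in Steps 1--3. So the dual complex lies in degrees $\le n-\#J$.
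\end{proof}

\subsection{Characteristic zero theory}\label{sec:char0}
Over $B$, let $P_r\subset Z_r$ be the open set where $s\cdot s\sh1\cdots s\sh{r-1}$ is invertible, for $r\geq1$. If $J$ is pure, $P_1$ is ordinary and we also put $P_0=X^{\rm ord}$. A \emph{$P$-system} is defined like a system, with $P_r$ in place of $Z_r$. We again identify it with its pull-backs along $p_1$. Thus morphisms, and identities between them, need only exist after increasing $r$.

\subsubsection*{Igusa tower sheaves}

\begin{prop}\label{prop:igusa}
To each continuous character $\chi:\TT\to B^\times$ one can attach a $P$-system $\Omega^\chi$, given by a line bundle with an invertible structure map. The construction is compatible with products of characters, change of $B$ and prime-to-$p$ isogenies, and $\mu\in\mathcal U$ acts by $\chi(\mu,\mu^2)$. If $\chi(t,t')=\prod\tau(t)^{x_\tau}\tau(t')^{y_\tau}$, then $\Omega^\chi\simeq\bs^x\bd^y$ canonically. For pure $J$, all of this holds in length $0$.
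\end{prop}
\begin{proof}
We construct two local systems $\LL,\LL'$ of rank one over $\Oo_F\otimes\Z_p$, with invertible structure maps, such that $\LL\otimes_\tau\Oo\simeq\bs_\tau$ and $\LL'\otimes_\tau\Oo\simeq\bd_\tau$. Then $\Omega^\chi$ is the line bundle associated by $\chi$ with the $\TT$-torsor of their trivialisations.

For pure $J$ this is the usual Igusa tower, as in \cite{Gro}. Over $X^{\rm ord}$, the multiplicative parts of the semi-abelian scheme and of its dual give local systems $\LL^{\rm m},\LL^{\rm et}$, with Hodge--Tate isomorphisms $\LL^{\rm m}\otimes_\tau\Oo\simeq\omega_\tau$ and $\LL^{\rm et}\otimes_\tau\Oo\simeq\omega'_\tau$. Let $\LL$ be $\LL^{\rm et}$ at the primes with $\Sigma_\p\subset J$ and $\LL^{\rm m}$ at the others, and let $\LL'=\LL^{\rm m}\otimes\LL^{\rm et}$. Over $P_1$, the maps $\psi^*$ on $\LL$ and $\varpi^{-1}\psi^*$ on $\LL'$ are isomorphisms.

Let $J$ be mixed. The special fibre of $P_r$ is open in $C_r$, so $P_r$ is smooth by Lemma \ref{lem:smooth}. On it $f_\tau$ is invertible on $\bs_\tau$, so all composites of consecutive maps $f_\tau$ have rank one.

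\emph{Infinite chains.} For $r\geq1$ the map $p_1:P_{r+1}\to P_r$ is affine. Indeed the lines $\im f_\tau\subset\hh_\tau(A_r)$ determine the lattices of $A_{r+1}$, so they define a finite map from $C_{r+1}$ to a $(\mathbb P^1)^n$-bundle over $C_r$. On $P_{r+1}$ these lines avoid the kernels of the preceding maps $f_\tau$, which is an affine condition. The same holds for $p_2$. Removing one isogeny at each end, we may therefore form the limit of the $P_{2r}$ over each $R_m$. This gives a flat formal $R$-scheme $\mathfrak S$ of chains $(A_i)_{i\in\Z}$, with a shift automorphism.

Its special fibre $S$ is reduced. By Lemma \ref{lem:smooth}, every local function at a finite level has zero differential at a higher level, and so becomes a $p$-th power. Thus $S$ is perfect, and its unique flat lift is $\mathfrak S=W(S)\otimes_{W(\Ff)}R$. A shift equivariant line bundle on $\mathfrak S_B$ descends to a finite level, and so does an isomorphism between two of them. After translating the indices, these give $P$-systems and isomorphisms of $P$-systems. So it suffices to construct $\LL$ and $\LL'$ on $\mathfrak S$, equivariantly for the shift.

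We use the following fact. Let $\mathcal R$ be a ring of ramified Witt vectors of a perfect ring. Then a unit $g$ of $\mathcal R[1/p]$ is locally a unit of $\mathcal R$ times a power of the uniformiser. Indeed the pointwise valuations of $g$ and $g^{-1}$ are upper semicontinuous and have sum zero, so they are locally constant.

\emph{The local systems.} Let $\DD_i$ be the Dieudonn\'e module of $A_i$ over $S$. The map $\DD_{i+k}\to\DD_i$ has rank one modulo $\varpi$, and its determinant is $\varpi^k$ times a unit. So its cokernel is invertible over $(\Oo_F\otimes W)/\varpi^k$. Hence the intersection $\DD_i^+$ of the images of these maps is a direct summand of rank one. Using $\psi'$ and the $\DD_{i-k}$, we get a summand $\DD_i^-$ in the same way. Modulo $\varpi$ these summands are $\im f$ and $\ker f$, which are complementary. So
\[
\DD_i=\DD_i^+\oplus\DD_i^-,\qquad\psi^*\DD^+_{i+1}=\DD_i^+,\qquad\psi^*\DD^-_{i+1}=\varpi\DD_i^- .
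\]
Frobenius is an isogeny of the invertible modules $\DD_0^+$ and $\wedge^2\DD_0$. By the fact above, it becomes an isomorphism after division, on each $\theta$-component, by a locally constant power of $\varpi$. Its invariants then form local systems $\LL,\LL'$ with $\LL\otimes W=\DD_0^+$ and $\LL'\otimes W=\wedge^2\DD_0$ \cite[Proposition 4.1.1]{Kat}. Their structure maps are $\psi^*$ and $\varpi^{-1}\wedge^2\psi^*$.

\emph{Comparison.} Rigidity of quasi-isogenies gives the functorial isomorphism of Berthelot--Ogus
\[
H^1_{\rm dR}(A_i/\mathfrak S)[1/p]\simeq\DD_i\otimes_W\Oo_{\mathfrak S}[1/p].
\]
By quasi-compactness and shift invariance, its denominators are bounded independently of $i$. If $\tau\notin J$, then $\omega_\tau(A_0)$ is the image of $\omega_\tau(A_k)$ for every $k>0$. So its component in $\DD_0^-$ is infinitely divisible by $\varpi$, hence zero, and $\omega_\tau[1/p]$ is the $\tau$-part of $\DD_0^+\otimes\Oo_{\mathfrak S}[1/p]$. If $\tau\in J$, the same argument with $\psi'$ shows that $\omega_\tau[1/p]$ is the $\tau$-part of $\DD_0^-\otimes\Oo_{\mathfrak S}[1/p]$.

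In both cases $\bs_\tau[1/p]\simeq\LL\otimes_\tau\Oo_{\mathfrak S}[1/p]$. We also have $\bd_\tau[1/p]\simeq\LL'\otimes_\tau\Oo_{\mathfrak S}[1/p]$. By the fact above, a unique locally constant power of a fixed uniformiser of $R$ turns each of these into an integral isomorphism. By uniqueness, the result is compatible with the shift and with prime-to-$p$ isogenies.
\end{proof}

If $\wp^mB=0$ and $N_0$ is as in \S\ref{sec:hecke}, we obtain in particular isomorphisms of $P$-systems
\begin{equation}\label{eq:eta}
\eta_\tau:\Oo\xrightarrow{\sim}\bs_\tau^{N_0}.
\end{equation}

\subsubsection*{Ordinary cohomology of $P$-systems}
In what follows, exponents of $\bs$ are multiples of $N_0$.

\begin{lemma}\label{lem:local}
Let $\G,\G'$ be systems over $B$, and let $\phi$ be a morphism between the $P$-systems that they define. For $N\gg0$ it induces a map $E_N(\phi):E(\G\bs^N)\to E(\G'\bs^N)$. We have $E_N(\mathrm{id})=\mathrm{id}$, and $E_N(\phi'\phi)=E_N(\phi')E_N(\phi)$ for $N\gg0$. The bounds on $N$ do not change if everything is tensored with a further system.
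\end{lemma}
\begin{proof}
Let $r$ be a length in which $\phi$ is defined. The system $\mathbf S=\bs\otimes\bs\sh1\otimes\dots\otimes\bs\sh r$ has structure map $\varsigma=s\cdots s\sh r$, whose non-vanishing locus is $P_{r+1}$. By shifting factors,
\[
E(\G\bs^N)=E(\G\,\mathbf S^k\bs^{N-(r+1)k})\qquad\text{for }N>(r+1)k .
\]
A map over $P_{r+1}$ between perfect complexes on $Z_{r+1}$ extends after multiplication by a power of $\varsigma$. Two extensions agree after multiplication by a further power. So for $k\gg0$ we may extend $\varsigma^k\,\phi\circ u_\G$ to a map $(\G\mathbf S^k)\sh1\to\G'\mathbf S^k$. Using it in place of the structure map in the definition of $T$, we get a map $T_\phi$ between the cohomology complexes. We have $T_{\rm id}=T$.

By base change, $T_{\phi'}T_\phi$ is induced by a map on $Z_{r+2}$. Apart from the structure maps of the remaining tensor factor, the restriction of this map to $P_{r+2}$ is
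\[
(\varsigma\cdot\varsigma\sh1)^k\,\phi'\phi\circ u_\G\circ u_\G\sh1 .
\]
The non-vanishing locus of $\varsigma\cdot\varsigma\sh1$ is $P_{r+2}$. So after increasing $k$ we have $TT_\phi=T_\phi T$ and $T_{\phi'}T_\phi=TT_{\phi'\phi}$. Put $E_N(\phi)=T^{-1}T_\phi$ on the ordinary parts. The maps $T_\phi$ commute with the trace in \eqref{eq:length} and with shifting other tensor factors. So for $N\gg0$ the map $E_N(\phi)$ does not depend on the choices. The extensions and identities used remain valid after tensoring with any system.
\end{proof}

Let $\Omega$ be a $P$-system of length $r$. Its underlying complex is a direct summand of the restriction of a perfect complex $\overline\Omega$ on $Z_r$ (\cite[\S5]{TT}; for derived schemes see \cite[\S9.6]{Lur}). Extend the structure map by zero on the complementary summand. For $k\gg0$, its product with $\varsigma^k$ extends to $Z_{r+1}$ and makes $\G=\overline\Omega\otimes\mathbf S^k$ a system. By \eqref{eq:eta}, $\Omega$ is a direct summand of the $P$-system defined by $\G$. Let $\pi$ be the corresponding idempotent, and define
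\[
E_\infty(\Omega)=\text{the image of $E_N(\pi)$ on }E(\G\bs^N),\qquad N\gg0 .
\]
By Lemma \ref{lem:local}, $\prod\eta_\tau$ induces isomorphisms $E(\G\bs^N)\simeq E(\G\bs^{N+N_0})$ for $N\gg0$, and these eventually commute with any given $E_N(\phi)$. So $E_\infty(\Omega)$ is independent of $N$ and of $\G$, and is functorial in $\Omega$. It is a perfect complex, and it commutes with change of $B$. If $\Omega$ comes from a system $\G$, it is $E(\G\bs^N)$ for $N\gg0$.

Let $\chi$ be trivial on $\mathcal U$. Then the Hecke operators away from $p$ act on $E_\infty(\Omega^\chi)$. Indeed Remark \ref{rmk:hecke} applies equally to the maps $T_\phi$, so $E_\infty$ has pull-back and trace maps for changes of tame level, and the two pull-backs of $\Omega^\chi$ to a Hecke correspondence are identified. On the compactification only systems of length $0$ occur here.

\subsubsection*{Construction of $p$-adic families}
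Let $\Lambda_m$ be the quotient of $\Lambda$ by the $m$-th power of its Jacobson radical, and let $\chi_m:\TT\to\Lambda_m^\times$ be the universal character. Take $\W=\omega$ and put $M_m=E_\infty(\Omega^{\chi_m})$. Then $M_{m+1}\otimes^L\Lambda_m\simeq M_m$, Hecke equivariantly. Represent each $M_m$ by a minimal complex of finite projective modules. A quasi-isomorphism of minimal complexes is an isomorphism, so
\[
M_J^\bullet=\varprojlim_mM_m
\]
is a bounded complex of finite projective $\Lambda$-modules. The groups of morphisms between the shifts of $M_m$ are finite. So $\mathrm{End}_{D(\Lambda)}(M_J^\bullet)=\varprojlim\mathrm{End}_{D(\Lambda_m)}(M_m)$, and the Hecke operators act on $M_J^\bullet$. Define $N_J^\bullet$ in the same way with $\W=\omega(-D)$. For mixed $J$ we work on $Y$, so $N_J^\bullet=M_J^\bullet$.

\begin{thm}\label{mainthm}
For every $J$-admissible weight $\kappa$ there are Hecke equivariant isomorphisms
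\[
M_J^\bullet\otimes^L_{\Lambda,\kappa}R\simeq e(T_p)\RG(X,\underline\omega^\kappa),\qquad
N_J^\bullet\otimes^L_{\Lambda,\kappa}R\simeq e(T_p)\RG(X,\underline\omega^\kappa(-D)).
\]
The complexes $M_J^\bullet$ and $N_J^\bullet$ have projective amplitude in $[\#J,n]$ and $[0,\#J]$ respectively. If $J$ is mixed, both are the same finite projective $\Lambda$-module placed in degree $\#J$.
\end{thm}
\begin{proof}
Let $\F=\bs^x\bd^y$ be the system attached to $\kappa$. Fix $m$ and a finite set of Hecke operators, and work over $R_m$. By Proposition \ref{prop:igusa}, for $N\gg0$ we have
\[
M_J^\bullet\otimes^L_{\Lambda,\kappa}R_m\simeq E_\infty(\F)\simeq E(\F\bs^N).
\]
Apply Lemma \ref{lem:local} to the $\eta_\tau$, to their inverses, and to the identities expressing their invariance under the chosen Hecke correspondences. After increasing $N$, each $\eta_\tau$ induces equivariant isomorphisms $E(\F'\bs^N)\simeq E(\F'\bs_\tau^{N_0}\bs^N)$, for all systems $\F'=\bs^{x'}\bd^y$ at once. For this $N$, take the $N_\tau$ of Proposition \ref{prop:raise}. Each $N_\tau-N$ is a non-negative multiple of $N_0$, so
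\[
E(\F\bs^N)\simeq E\Big(\F\otimes\bigotimes_\tau\bs_\tau^{N_\tau}\Big)\simeq E(\F)\simeq e(T_p)\RG(X,\underline\omega^\kappa)\otimes^L_RR_m .
\]
For mixed $J$ the last isomorphism is Lemma \ref{lem:open}(ii).

Thus for each $m$ and each finite set of Hecke operators, the finite set of equivariant isomorphisms modulo $\wp^m$ is non-empty. The inverse limit of these sets is non-empty. Since both complexes are perfect over $R$, an element of the limit is an isomorphism over $R$ commuting with all the Hecke operators. The proof for $N_J^\bullet$ is the same.

The projective amplitude can be computed modulo the maximal ideals of $\Lambda$. Such an ideal corresponds to a character $\TT\to\Ff^\times$, which can be written as $\prod\tau(t)^{x_\tau}\tau(t')^{y_\tau}$ with all $x_\tau\geq2$. The reduction of our complex is then $E(\bs^x\bd^y\bs^N)$ for $N\gg0$. The bounds follow from Theorem \ref{thm:vanishing}, together with Lemma \ref{lem:open}(ii) when $J$ is mixed. In that case both bounds apply to the same complex, which proves the last assertion.
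\end{proof}

\begin{rmk}\label{rmk:iwahori}
Let $J$ be mixed, and assume only that $k_\tau\le0$ on $J$ and $k_\tau\geq2$ off $J$. In the proof of classicality, the last admissibility condition was used only for the second isomorphism of Proposition \ref{prop:gamma}. Omitting that step gives $M_J^\bullet\otimes^L_{\Lambda,\kappa}R_m\simeq E(\F\otimes\bigotimes_\p\bG_\p)$, where $\bG_\p$ is the system $\bG$ for the prime $\p$. This is the ordinary cohomology of a line bundle on $Y_0(p)_{R_m}$. By \eqref{eq:gamma}, the operator is an integral model of the normalised $U_p$.
\end{rmk}

\end{document}
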